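\documentclass[reqno]{amsart}
\usepackage{amssymb,amsfonts}
\usepackage{fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\one}{\mathbf 1}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\map}{\operatorname{map}}
\newcommand{\mmod}{/\!\!/}
\begin{document}
\title{Commutative thickenings of the Brown--Peterson spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that for every prime $p$ and every $n$ there is an $E_n$-ring
spectrum which is a finite wedge of shifted copies of the $p$-complete
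Brown--Peterson spectrum. These ring spectra form a tower whose limit is an
$E_\infty$-ring spectrum. Using a topological derivation of the second stage of
the tower we also prove that $BP$ itself is an $E_{2p-2}$-ring spectrum.
\end{abstract}
\maketitle

\section{Introduction}
The aim of this paper is to show that the Brown--Peterson spectrum $BP$ can be
made commutative to any finite order by adding finitely many copies of itself in
negative degrees, and to use this to improve the known multiplication on $BP$.

Lazarev \cite{Laz} proved that $BP$ is an $A_\infty$ retract of $MU_{(p)}$. He
suggested that a commutative version of this splitting might answer May's
question whether $BP$ is an $E_\infty$-ring. The answer turned out to be
negative: by theorems of Lawson \cite{Law} for $p=2$ and Senger \cite{Sen} for odd
$p$, it is not even $E_{2p^2+4}$. In the other direction Basterra and Mandell
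\cite{BM} showed that $BP$ is $E_4$, and Lee \cite{Lee} has recently given it the
structure of an $E_{\max(5,2p-3)}$-algebra over $MU$. Senger asked how the largest
possible commutativity of $BP$ depends on $p$.

Our first result, Theorem \ref{main}, shows that every finite order of the
obstruction of Lawson and Senger disappears in a finite extension. Put $q=2p-2$.
We construct an $E_{kq-1}$-ring spectrum $BP\{k\}$ which is a wedge of at most
$2^{k-1}$ shifted copies of the $p$-completion $BP_p$. One copy lies in degree $0$
and the others in degrees $-q,\ldots,-(k-1)q$. For example
$BP_p\vee\Sigma^{-q}BP_p$ is an $E_{4p-5}$-ring. The limit of the $BP\{k\}$ is an
$E_\infty$-ring. The theorem holds at all primes, including $2$. The case $k=1$
is contained in Lee's theorem, and we claim no novelty for it. The highly
commutative wedges of copies of $BP$ previously known to us, such as $MU_{(p)}$,
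all have infinitely many summands.

Our second result, Theorem \ref{second}, is that $BP$ is an $E_{2p-2}$-ring. For
$p\geq5$ this improves the best known lower bound in Senger's question by one. We
do not determine the optimal value, and we make no assertion about $MU$-algebra
structures.

Section 2 fixes a category of formal duals of spectra and recalls an estimate for
cell algebras. In Section 3 we decompose the cochains on Eilenberg--MacLane
spaces $K(W(\F_{p^r}),2)$ by weight and let $r$ tend to infinity. The result is a
graded commutative algebra whose homology is the even part of Carlsson's algebra
\cite{Car}; for finite $r$ the decomposition in homology is due to Campbell and
Selick \cite{CS}. In Section 4 we remove from this algebra the classes whose degree
is low compared with their weight, and then invert one class. Obtaining
Brown--Gitler type spectra from classifying spaces goes back to Goerss \cite{Goe},
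and constructing $E_n$-quotients by a vanishing line is Burklund's method
\cite{Bur}. In Section 5 we cut $BP$ out of $BP\{2\}$ by a derivation.

\emph{Notation.} Homology has coefficients in $\F_p$, and $P=\sum_iP^i$ is the
total reduced power, with $P^i=Sq^{2i}$ at $p=2$. We write $\mathcal P$ for the
quotient of the Steenrod algebra by the two-sided ideal generated by the
Bockstein. Its dual is $\mathcal P_*=\F_p[t_1,t_2,\ldots]$, on which
$Pt_j=t_j+t_{j-1}^p$ with $t_0=1$. By \cite{BP} a bounded below $p$-local or
$p$-complete spectrum of finite type whose cohomology is free over $\mathcal P$ is
a wedge of shifted copies of $BP$, respectively $BP_p$. Until the last proof of
the paper the sphere $S$ and all finite spectra are $p$-complete. We use the
language of \cite{HA}.

\section{Dual spectra and cell algebras}
The homology of the Spanier--Whitehead dual of an infinite complex need not be the
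cohomology of that complex. We therefore work with formal duals.

Let $\cS$ be the symmetric monoidal $\infty$-category of bounded below
$p$-complete spectra whose homology is finite in each degree. Write $K^\vee$ for
the object of $\cS^{op}$ corresponding to $K$. Let $\cC$ be the localization of
$\operatorname{Ind}(\cS^{op})$ at the maps
\[
\bigoplus_i K_i^\vee\longrightarrow\Big(\bigoplus_iK_i\Big)^\vee,
\]
where $K_i$ is a sequence in $\cS$ whose connectivity tends to infinity. This
class of maps is closed under tensoring with objects of $\cS^{op}$. These objects
are local, because $\bigoplus K_i=\prod K_i$. So $\cC$ is a stable presentably
symmetric monoidal $\infty$-category containing $\cS^{op}$ as a full subcategory.
We say that the objects of $\cS^{op}$ have \emph{finite type}, and denote the unit
by $\one$.

The formula $H_i(K^\vee)=H^{-i}(K)$ extends to a homology theory on $\cC$ with a
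K\"unneth isomorphism. It detects equivalences between objects of finite type.
Spanier--Whitehead duality identifies finite spectra with the objects of finite
type whose total homology is finite. The lax symmetric monoidal functor
$\map(\one,-)$ from $\cC$ to spectra is the identity on them.

Let $Y$ be the colimit in $\operatorname{Ind}(\cS^{op})$ of a sequence of
$b$-connective finite spectra $Y_j$. Then
$\map(K^\vee,Y)=\operatorname{colim}_jK\otimes Y_j$, and therefore
\begin{equation}\label{conn}
\map(K^\vee,Y)\text{ is $(b+c)$-connective if $K$ is $c$-connective.}
\end{equation}
In particular $Y$ is local, so it is also the colimit in $\cC$.

We shall consider graded objects $X=\{X_a\}$ of $\cC$ and call $a$ the
\emph{weight}.

\begin{defi}
A homology class of degree $i$ and weight $a$ has \emph{depth} $-i-2a$. A graded
object with pieces of finite type is \emph{$e$-deep} if all its homology has depth
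at least $e$.
\end{defi}

Depth is additive under tensor products, and suspension lowers it by one. The
object $K^\vee$, placed in weight $a$, is $e$-deep exactly when $K$ is
$(2a+e)$-connective.

Now consider nonnegatively graded $E_n$-algebras, with the unit as weight zero
part, in a stable presentable category which is at least $E_n$-monoidal. Given
such an algebra $A$ and a map $K\to A_a$ with $a>0$, let $A\mmod K$ be the pushout
of $A\leftarrow\operatorname{Free}(K)\to\one$. It agrees with $A$ below weight $a$,
and its weight $a$ part is the cofibre of $K\to A_a$. An extension of a map $A\to T$
to $A\mmod K$ is the same as a nullhomotopy of $K\to T_a$. We say that $A\mmod K$
is obtained by attaching the cell $\Sigma K$.

\begin{lem}\label{cells}
Suppose that $A$ is obtained from the unit by successively attaching cells
$W_1,\ldots,W_{a-1}$, where $W_b$ has weight $b$. Then $A_a$ is built by finitely
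many extensions from objects
\[
\Sigma^j(W_{b_1}\otimes\cdots\otimes W_{b_r}),\qquad r\geq2,\quad
b_1+\cdots+b_r=a,\quad 0\leq j\leq(n-1)(r-1).
\]
\end{lem}
\begin{proof}
Give $W_b$ filtration $2b-1$. A product of earlier cells of total weight $b$ has
filtration at most $2b-2$, so every attaching map lowers filtration. The
associated graded algebra is therefore free on $\bigoplus W_b$; compare
\cite[Section 6]{GKRW}. Its part of arity $r$ is the colimit of a local system with
fibre $(\bigoplus W_b)^{\otimes r}$ over the space of unordered configurations of
$r$ points in $\mathbb R^n$. This space has the homotopy type of a finite complex
of dimension $(n-1)(r-1)$.
\end{proof}

\section{Weight decomposition of cochains on Eilenberg--MacLane spaces}
In this section we construct the commutative algebra from which all our ring
spectra will be obtained.

\begin{prop}\label{B}
There is a contravariant functor $V\mapsto B(V)$ from finitely generated free
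$\Z_p$-modules to $\Z[1/p]$-graded commutative algebras in $\cC$, with pieces of
finite type, such that $B=B(\Z_p)$ has the following properties.
\begin{enumerate}
\item $H_*B=\F_p[z_j:j\in\Z]$, where $z_j$ has degree $-2$ and weight $p^j$, and
$Pz_j=z_j+z_{j-1}^p$.
\item The two projections induce an equivalence $B\otimes B\simeq B(\Z_p^2)$.
\item Addition induces a map $\Delta:B\to B\otimes B$ with
$\Delta z_j=z_j+z_j'$, where primes refer to the second factor.
\end{enumerate}
\end{prop}
\begin{proof}
Let $r\neq p$ be a prime, and put $\kappa=\F_{p^r}$ and $N=p^r-1$. The group
$\Pi=\kappa^\times\rtimes\operatorname{Gal}(\kappa/\F_p)$ has order prime to $p$.
It acts on the Witt vectors $W(\kappa)$, with $\kappa^\times$ acting through
multiplication by Teichm\"uller representatives. Hence it acts on the space
$X=K(V\otimes W(\kappa),2)$.

Let $Q$ be the finite \'etale $S$-algebra with $\pi_0Q=W(\kappa)[u]/(u^N-1)$, graded
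by $\Z/N$ with $u$ of weight one. Let $t\in\kappa^\times$ act on $\pi_0Q$ by
$u\mapsto[t]u$, and let the Galois group act on the coefficients. The grading and
the action lift uniquely to $Q$, because finite \'etale $S$-algebras are equivalent
to finite \'etale $\Z_p$-algebras and a $\Z/N$-grading is a coaction of an \'etale
Hopf algebra. Define
\[
B^r(V)=\big((\Sigma^\infty_+X)^\vee\otimes Q\big)^{h\Pi},
\]
and regrade it along $\Z[1/p]\to\Z/N$. The homotopy fixed points form a direct
summand, whose homology is the ring of invariants.

For $V=\Z_p$ the ring $H^*(X;\kappa)$ is polynomial on
$\operatorname{Hom}(\kappa,\kappa)$. This has the basis
$\zeta_j:x\mapsto x^{p^j}$ for $j\in\Z/r$. The Galois group fixes $\zeta_j$, and $t$
multiplies it by $t^{-p^j}$. So $H_*B^r(\Z_p)$ is the polynomial ring over $\F_p$ on
the classes $z_j=\zeta_ju^{p^j}$.

Since $Q$ is a sum of spheres, $P$ is linear over $H_*Q$. Write
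$\zeta_j=\sum a_i\alpha_i$ with $a_i\in\kappa$ and
$\alpha_i\in\operatorname{Hom}(\kappa,\F_p)$. Then
$\zeta_{j-1}=\sum a_i^{1/p}\alpha_i$, and so
\[
P\zeta_j=\zeta_j+\sum a_i\alpha_i^p=\zeta_j+\zeta_{j-1}^p .
\]
Thus $Pz_j=z_j+z_{j-1}^p$. For general $V$ there is one such family of generators
for each basis vector.

Next we show that this description stabilizes. Fix $a\in\Z[1/p]$ and $e\geq0$.
There are only finitely many monomials of length $e$ and weight $a$ in variables
indexed by $\Z$. We claim that for large $r$ they reduce bijectively to the
monomials of length $e$ and weight $a\bmod N$ in variables indexed by $\Z/r$.
Injectivity is clear.

For surjectivity we may shift the indices and assume that $a$ is an integer, say
with $|a|<p^\ell$. Choose $g$ with $p^g>e+2$. If $r$ is large, then for any $e$
residues modulo $r$ there are $g$ consecutive residues avoiding both them and
$0,\ldots,\ell$. So the given residues lift to integers $j_1,\ldots,j_e$ in an
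interval $[-c,r-c-g)$ which contains $0,\ldots,\ell$. If the monomial has weight
$a\bmod N$, then $p^c(\sum p^{j_i}-a)$ is an integer divisible by $N$. Its absolute
value is at most $(e+1)p^{r-g}<N$, so it is zero. This proves the claim.

Consider sequences in $\cS$ which are uniformly bounded below and whose Betti
numbers are bounded in each degree. Choose a nonprincipal ultrafilter and take the
$p$-completion of the ultraproduct. The result of applying this to the constant
sequence $S$ is $S$, since the groups $\pi_i(S/p)$ are finite. Induction over
minimal cell structures then shows that this operation takes values in $\cS$,
commutes with smash products, and induces the ultraproduct on homology.

By the claim, it applies to the preduals of the $B^r(V)_a$ as $r$ varies. Let $B(V)$
be the resulting graded commutative algebra. Properties (1) and (3) follow from the
claim. Each weight and degree contains only finitely many monomials, so
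$(B\otimes B)_a$ has finite type by the definition of $\cC$. The map in (2) is an
isomorphism on homology, and is therefore an equivalence.
\end{proof}

Let $D(V)$ be the part of $B(V)$ of integer weight, and put $D=D(\Z_p)$. These
algebras are nonnegatively graded, with weight zero part $\one$. The variables of
index $j\geq0$ have integer weight, so
\[
H_*D(V)=\cA\otimes C .
\]
Here $\cA$ is the polynomial ring on the variables of index $j\geq0$, and $C$ is
spanned by the monomials of integer weight in the variables of index $j<0$. Every
monomial of $\cA$ has depth at most zero.

\begin{lem}\label{count}
The depth of every nonconstant monomial of $C$ is a positive multiple of $q$. The
monomials of depth $q$ are those of length $p$ in the variables of index $-1$.

For $V=\Z_p$ the number $c_e$ of monomials of depth $eq$ is the number of sequences
$n_0,n_1,\ldots$ of nonnegative integers with sum $e$ and $n_{j+1}\leq pn_j$. In
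particular $c_0=c_1=1$, and $c_e\leq2^{e-1}$ for $e>0$.
\end{lem}
\begin{proof}
Given a monomial of $C$, let $n_j$ be $p^j$ times the weight of its factors of index
less than $-j$. This is an integer. The monomial has weight $n_0$, and it has
$pn_{j-1}-n_j$ factors of index $-j$. Hence its depth is
\[
2\sum_{j\geq1}(pn_{j-1}-n_j)-2n_0=q\sum_{j\geq0}n_j .
\]
For $V=\Z_p$ the sequence $(n_j)$ determines the monomial, and every sequence as in
the statement occurs. The nonzero terms of such a sequence form a composition of
$e$.
\end{proof}

For a positive multiple $d$ of $q$, let $C^{\geq d}$ be the ideal of $C$ spanned by
the monomials of depth at least $d$. Put $J_d=\cA\otimes C^{\geq d}$. The quotient
$H_*D(V)/J_d$ is finite in each weight and is concentrated in depth less than $d$.

\section{Thickenings via cell attachments}
We now realize these quotients as $E_n$-algebras.

\begin{prop}\label{quot}
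Let $d$ be a positive multiple of $q$ and let $1\leq n<d$. There is a graded
$E_n$-algebra $A$ over $D(V)$ with the following properties.
\begin{enumerate}
\item The unit induces an isomorphism $H_*D(V)/J_d\cong H_*A$, and every $A_a$ is a
finite spectrum.
\item Let $T$ be a graded $E_n$-algebra over $D(V)$ whose pieces are finite spectra
with homology of depth less than $d$. Then there is a map $A\to T$ of graded
$E_n$-algebras over $D(V)$.
\end{enumerate}
For $V=\Z_p^2$ we may construct $A$ compatibly with the additional grading of
$B\otimes B$ by the weight of the second factor.
\end{prop}
\begin{proof}
In this proof write $D$ for $D(V)$, $\bar D$ for its part of positive weight,
$H=H_*D$, $\fm=H_*\bar D$ and $J=J_d$. We attach one cell in each weight. Suppose
that $A$ has been obtained from $D$ by attaching cells $D\otimes\Sigma K_b$ for
$b<a$, where $K_b$ is $d$-deep and of weight $b$. Suppose also that (1) holds below
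weight $a$. By Lemma \ref{cells} the object $A_a$ has finite type. We compute its
homology in depth less than $d$ from the cofibre sequence
\begin{equation}\label{cof}
(\bar D\otimes_DA)_a\longrightarrow A_a\longrightarrow(\one\otimes_DA)_a .
\end{equation}

The algebra $\one\otimes_DA$ is obtained from $\one$ by attaching the cells
$\Sigma K_b$, which are $(d-1)$-deep. For $r\geq2$ we have
\[
r(d-1)-(n-1)(r-1)=(d-1)+(r-1)(d-n)\geq d .
\]
So by Lemma \ref{cells} the last term of \eqref{cof} is $d$-deep.

The first term of \eqref{cof} involves $A$ only below weight $a$. Its bar
filtration is finite, and gives a spectral sequence whose $E^2$-term is the weight
$a$ part of $\Tor^H(\fm,H/J)$. For $s\geq1$,
\[
\Tor_s^H(\fm,H/J)\cong\Tor_s^H(\F_p,J)\cong\Tor_s^C(\F_p,C^{\geq d}).
\]
By the bar complex and Lemma \ref{count}, this group has internal depth at least
$d+sq$. It therefore contributes in depth at least $d+s(q-1)>d$, and so do the
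differentials that it supports. The remaining line is $\Tor_0=\fm/\fm J$. This agrees
with $\fm/J$ in depth less than $d$, because $J/\fm J$ is generated by
$C^{\geq d}$.

It follows that the unit identifies $(H/J)_a$ with the part of $H_*A_a$ of depth
less than $d$. Write $A_a=X^\vee$, and let $X'$ be the $(2a+d-1)$-skeleton of a
minimal cell structure on $X$. Then $K_a=(X/X')^\vee$ is $d$-deep, and the cofibre of
$K_a\to A_a$ is a finite spectrum with homology $(H/J)_a$. Attaching the cell
$D\otimes\Sigma K_a$ completes the inductive step. In the presence of the additional
grading we choose the skeleton separately in each summand of $X$.

Let $A$ be the colimit of this process. It satisfies (1). For $T$ as in (2), every
map $K_a\to T_a$ is null by \eqref{conn}. So the unit of $T$ extends over all the
cells.
\end{proof}

Let $R_k$ be the algebra given by the proposition for $V=\Z_p$, $d=kq$ and
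$n=kq-1$. Its pieces are finite, so we may also regard it as a graded
$E_{kq-1}$-ring spectrum. From now on $\cA=\F_p[z_0,z_1,\ldots]$, and we assume that
$kq\geq4$. This excludes only the case $p=2$, $k=1$.

\begin{lem}\label{sph}
Some power of $z_0\in H_*R_k$ is the Hurewicz image of a homotopy class $x$.
\end{lem}
\begin{proof}
The homology is even, so $z_0$ lifts to $\pi_*(R_k\otimes H\Z_p)$. For $j>0$ the
obstruction to lifting a class from $\pi_*(R_k\otimes\tau_{\leq j-1}S)$ to
$\pi_*(R_k\otimes\tau_{\leq j}S)$ is a derivation with values in
$\pi_*(R_k\otimes H\pi_jS)$. The ring $R_k$ is homotopy commutative and $\pi_jS$ is a
finite $p$-group. Hence the obstruction vanishes on a suitable $p$-power of any class
of even degree.

So some $z_0^a$ lifts to $\pi_{-2a}((R_k)_a\otimes\tau_{\leq kq}S)$. This group equals
$\pi_{-2a}(R_k)_a$, because $(R_k)_a$ has no cells below dimension $-2a-kq+1$.
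\end{proof}

The localization $R_k[x^{-1}]$ is again a graded $E_{kq-1}$-ring. It does not depend
on $x$, since every class with Hurewicz image a power of $z_0$ acts invertibly on
it.

\begin{defi}
The $k$th \emph{thickening} $BP\{k\}$ is the weight zero part of $R_k[x^{-1}]$.
\end{defi}

\begin{theorem}\label{main}
Let $p$ be any prime and let $c_e$ be as in Lemma \ref{count}.
\begin{enumerate}
\item $BP\{k\}$ is an $E_{kq-1}$-ring spectrum, and as a spectrum
\[
BP\{k\}\simeq\bigvee_{e=0}^{k-1}(\Sigma^{-eq}BP_p)^{\vee c_e}.
\]
There are at most $2^{k-1}$ summands.
\item There are maps of $E_{kq-1}$-rings $BP\{k+1\}\to BP\{k\}$ which are split
surjections of spectra.
\item The limit of this tower is an $E_\infty$-ring spectrum, equivalent as a
spectrum to $\prod_{e\geq0}(\Sigma^{-eq}BP_p)^{\vee c_e}$.
\end{enumerate}
\end{theorem}
\begin{proof}
The homology of $BP\{k\}$ is the weight zero part of $(H_*D/J_{kq})[z_0^{-1}]$. Put
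$t_j=z_j/z_0^{p^j}$. Then this homology is free over $\F_p[t_1,t_2,\ldots]$ on the
classes $\mu/z_0^w$, where $\mu$ runs over the monomials of $C$ of depth $eq<kq$ and
$w$ is the weight of $\mu$. Such a class has degree $-eq$. The telescope defining
$BP\{k\}$ is bounded below and stabilizes in each range of degrees. So $BP\{k\}$ is
$p$-complete and of finite type.

Replacing a factor $z_j$ with $j\leq0$ by $z_{j-1}^p$ raises the depth of the
$C$-part of a monomial by $q$. Hence the ideals $J_{eq}$ are stable under $P$. On the
successive quotients of this filtration, $P$ fixes $z_0$ and the monomials of $C$,
and $Pt_j=t_j+t_{j-1}^p$ with $t_0=1$. The $e$th quotient is thus a sum of $c_e$
copies of $\Sigma^{-eq}\mathcal P_*$. Dually, $H^*BP\{k\}$ is an iterated extension of
free $\mathcal P$-modules, and so is free. This proves (1).

Apply Proposition \ref{quot} with $d=(k+1)q$ and $n=kq-1$. The resulting algebra maps
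to both $R_{k+1}$ and $R_k$. The first map is an isomorphism on homology, and hence
an equivalence. We obtain a map of $E_{kq-1}$-algebras $R_{k+1}\to R_k$ which induces
the quotient map on homology. Inverting $x$ and taking weight zero gives the map in
(2). Its fibre has cohomology free over $\mathcal P$, and so is a wedge of even shifts
of $BP_p$. The map splits because $BP_p^*BP_p$ is concentrated in even degrees.

For each $k$, the part of the tower from stage $k$ onward is a tower of
$E_{kq-1}$-rings. Its limit is therefore an $E_{kq-1}$-ring, and these structures
are compatible as $k$ varies. Since $E_\infty$ is the colimit of the operads $E_n$,
they define an $E_\infty$-structure. The description of the underlying spectrum
follows from (2).
\end{proof}

\begin{cor}
For every prime $p$ and every $n$, some nonzero finite wedge of shifted copies of
$BP_p$ is an $E_n$-ring spectrum.
\end{cor}

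\section{A derivation of the second thickening}
The first thickening is $BP_p$ with an $E_{2p-3}$-structure. In this section we use
the second thickening, which is much more commutative, to do better.

\begin{theorem}\label{second}
The $p$-local Brown--Peterson spectrum $BP$ admits the structure of an
$E_{2p-2}$-ring spectrum.
\end{theorem}

For $p=2$ this follows from \cite{BM}, so we assume that $p$ is odd. Put
$y=z_{-1}^p$, so that $H_*R_2=\cA[y]/(y^2)$. The plan is to realize
$\partial/\partial y$ by a derivation of $E_q$-rings and to take its kernel. The
derivation will be the coefficient of $y'=(z_{-1}')^p$ in the coproduct $\Delta$.
The difficulty is that this coefficient has to be extracted in the presence of the
cross terms $z_{-1}^{p-i}(z_{-1}')^i$.

Let $F$ be the $E_{2q-1}$-algebra given by Proposition \ref{quot} for $V=\Z_p^2$ and
$d=2q$. By Lemma \ref{count} its homology is free over $\F_p[z_j,z_j':j\geq0]$ on $1$
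and the classes $z_{-1}^{p-i}(z_{-1}')^i$ for $0\leq i\leq p$. The product of any two
of the latter classes is zero.

Call the weight of the second factor the \emph{right weight}, and let $F(c)$ be the
part of $F$ of right weight $c$. It vanishes unless $c$ is a nonnegative multiple of
$1/p$. Put $R=F(0)$. This is an $E_{2q-1}$-algebra over $D$ with homology
$\cA[y]/(y^2)$. The category of graded left $R$-modules is $E_{2q-2}$-monoidal, and
$F$ is an $E_{2q-2}$-algebra in it. We shall only use its $E_q$-structure.

\begin{lem}\label{M}
There is a graded left $R$-module $M$ such that:
\begin{enumerate}
\item $H_*M$ is free over $\cA[z_0^{-1}]$ on a class $m$ of weight $1$ and degree
$-2p$, and $y$ acts on it by zero;
\item $M_a$ is a telescope of $(-2a-q)$-connective finite spectra, and its underlying
spectrum is $\Sigma^{-2a-q}BP_p$.
\end{enumerate}
\end{lem}
\begin{proof}
The algebra given by Proposition \ref{quot} for $V=\Z_p$, $d=2q$ and $n=1$ maps to $R$
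by an equivalence, and it also maps to $R_1$. This makes $R_1[x^{-1}]$ a left
$R$-module. Let $M$ be its $2p$-fold desuspension, with the weights raised by one.
The weight $a$ part of $R_1[x^{-1}]$ has homology $z_0^a\mathcal P_*$, and so is
$\Sigma^{-2a}BP_p$.
\end{proof}

Let $X$ be a nonnegatively graded $R$-module with pieces of finite type. Say that $X$
is \emph{$e$-deep over $R$} if $\one\otimes_RX$ is $e$-deep. These bounds add under
tensor products over $R$.

\begin{lem}\label{deep}
\begin{enumerate}
\item If $X$ is $q$-deep over $R$, then $\pi_{-1}\map_R(X,M)=0$.
\item Suppose that $H_*X$ is free over $\cA$ on one class of depth $e$, and that $y$
acts on it by zero. Then $X$ is $e$-deep over $R$.
\end{enumerate}
\end{lem}
\begin{proof}
Induction on weight gives an exhaustive filtration of $X$ with quotients
$R\otimes(\one\otimes_RX)_a$. By \eqref{conn} and Lemma \ref{M}, each quotient has a
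connective spectrum of maps to $M$. So $\map_R(X,M)$ is the limit of a tower of
connective spectra with connective fibres. This proves (1).

For (2), the K\"unneth spectral sequence for $\one\otimes_RX$ starts from a shift of
$\Tor^{\F_p[y]/(y^2)}(\F_p,\F_p)$. Its $s$th line contributes in depth $e+s(q-1)$.
\end{proof}

Give $M$ right weight one. Let $R\oplus M$ be the trivial square-zero extension, that
is, the free $E_q$-algebra over $R$ on $M$ truncated above right weight one.

\begin{lem}\label{phi}
There is a map $\varphi:F\to R\oplus M$ of $E_q$-algebras over $R$ which preserves
both weights and satisfies $\varphi_*(y')=m$.
\end{lem}
\begin{proof}
We build $F$ from $G_0=R$ by attaching $E_q$-cells in order of right weight. Given
$G_{i-1}\to F$, let $W_i$ be the cofibre of $G_{i-1}(i/p)\to F(i/p)$, and obtain
$G_i\to F$ by attaching the cell $W_i$. The colimit of the $G_i$ is $F$.

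We claim that, over $R$, the module $G_{i-1}(i/p)$ is $(q+1)$-deep for $0<i\leq p$,
and $W_i$ is $q$-deep for $0<i<p$. We argue by induction on $i$. If the earlier cells
are $q$-deep, the first assertion follows from Lemma \ref{cells}, since
\[
rq-(q-1)(r-1)=q+r-1\geq q+1\qquad\text{for }r\geq2 .
\]
For $0<i<p$ the homology of $F(i/p)$ is $\cA\cdot z_{-1}^{p-i}(z_{-1}')^i$. So $F(i/p)$
is $q$-deep over $R$ by Lemma \ref{deep}. The module $W_i$ is an extension of this and
$\Sigma G_{i-1}(i/p)$, and the claim follows.

Next we construct a map $W_p\to M$. The homology of $F(1)$ is free over $\cA$ on
$z_0'$, $yz_0'$ and $y'$. Let $Y$ be the part of $F(1)$ of total weight one. It has
two cells, $y'$ in dimension $-2p$ and $z_0'$ in dimension $-2$. The spectrum
$M_1\simeq\Sigma^{-2p}BP_p$ has no odd homotopy, so there is a map $Y\to M_1$ taking
$y'$ to $m$. Extend it to an $R$-module map $R\otimes Y\to M$.

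The map $R\otimes Y\to F(1)$ is surjective on homology, with kernel $\cA\cdot yy'$.
Its cofibre is therefore $(2q-1)$-deep over $R$. The module $\Sigma G_{p-1}(1)$ is
$q$-deep over $R$, so the cofibre of the composite $R\otimes Y\to F(1)\to W_p$ is
$q$-deep over $R$ as well. By Lemma \ref{deep} our map extends to $W_p\to M$.

Now map $G_{p-1}$ to $R\oplus M$ through its projection to right weight zero.
Extensions of this map over the cell $W_p$ correspond to module maps $W_p\to M$, and
we take the one just constructed. The remaining cells have right weight greater than
one, where the target is zero. So we obtain $\varphi$. In right weight one it is the
composite $F(1)\to W_p\to M$, which takes $y'$ to $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{second}]
Forget the right weight, and regard $F$ as an $E_{2q-1}$-algebra over $D$ by means of
$\Delta:D\to D(\Z_p^2)$. Proposition \ref{quot}(2) gives a map $s:R_2\to F$ over $D$.
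On homology $s(z_j)=z_j+z_j'$ and $s(y)=y+y'$. Consider the map of graded $E_q$-rings
\[
\varphi s=(\epsilon,\delta):R_2\longrightarrow R\oplus M .
\]
The map $\epsilon_*$ is the identity of $\cA[y]/(y^2)$. The map $\delta_*$ is a
derivation with $\delta_*(y)=m$. Since $y$ acts by zero on $H_*M$,
\begin{equation}\label{der}
\delta_*(fy)=fm\qquad\text{for all }f\in\cA .
\end{equation}

Choose $x\in\pi_*R_2$ as in Lemma \ref{sph}. The class $\epsilon x$ acts invertibly on
$M$, and it differs from $\varphi s(x)$ by an element of square zero. So inverting
either class in $R\oplus M$ gives $R[(\epsilon x)^{-1}]\oplus M$. Let $R^\flat$ be the
weight zero part of $R[(\epsilon x)^{-1}]$. Define an $E_q$-ring $L$ as the pullback of
\[
BP\{2\}\xrightarrow{\ (\epsilon,\delta)\ }R^\flat\oplus M_0
\xleftarrow{\ (1,0)\ }R^\flat .
\]
The underlying spectrum of $L$ is the fibre of $\delta:BP\{2\}\to M_0$. By
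\eqref{der}, $\delta_*$ maps the ideal $(y/z_0)$ of $H_*BP\{2\}$ isomorphically onto
$H_*M_0$. Hence $H_*L=\ker\delta_*$, and the projection
\[
H_*L\longrightarrow H_*BP\{2\}/(y/z_0)=\mathcal P_*
\]
is an isomorphism of rings and of modules over the Steenrod algebra. Thus
$L\simeq BP_p$.

It remains to pass to the $p$-local spectrum. The ring $H_*(L;\Z_p)$ is torsion free
and polynomial modulo $p$. So $\pi_*L[1/p]$ is polynomial over $\Q_p$ on generators of
degrees $2p^j-2$.

Let $U$ be the free rational $E_\infty$-ring on generators of these degrees. Since $q$
is even, the $q$-fold bar construction of $U$ is the symmetric algebra on the $q$-fold
suspensions of the generators, and is concentrated in even degrees. So $U$ has an
$E_q$-cell structure with only even cells, among which are the generators. The ring
$L[1/p]$ has no odd homotopy. There is therefore a map of $E_q$-rings $U\to L[1/p]$
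taking the generators to polynomial generators.

The pullback $L\times_{L[1/p]}U$ is a connective $p$-local $E_q$-ring of finite type
whose $p$-completion is $L$. Its cohomology is $\mathcal P$, so it is $BP$.
\end{proof}

The proof also gives a multiplicative splitting, analogous to the splitting of $BP$
off $MU_{(p)}$ in \cite{Laz}.

\begin{cor}
For odd $p$, the spectrum $BP_p$ is a retract, as an $E_{2p-3}$-ring, of the
$E_{4p-5}$-ring $BP\{2\}\simeq BP_p\vee\Sigma^{-q}BP_p$.
\end{cor}
\begin{proof}
The composite $L\to BP\{2\}\to BP\{1\}$ is a map of $E_{q-1}$-rings and an isomorphism
on homology.
\end{proof}

\begin{rem}
The estimate in Lemma \ref{phi} has no room to spare. For $E_{q+1}$-algebras, Lemma
\ref{cells} shows only that $G_{p-1}(1)$ is $q$-deep, and the obstruction to the
existence of $\varphi$ no longer vanishes for reasons of degree. Going beyond
$E_{2p-2}$ therefore needs a further argument. The largest $n$ for which $BP$ is an
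$E_n$-ring is not determined here.
\end{rem}

\end{document}
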